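\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Spacings of eigenvalues in arbitrary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Katz and Sarnak proved that a random element of a large compact classical
group has GUE eigenvalue spacings in the defining representation. We
determine the spacings in all the other irreducible representations. They
are Poisson, for a single typical element and uniformly in the highest
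weight. For exterior powers and spin representations, this is the
Berry--Tabor prediction for randomly driven free fermions. We also prove that
prediction for Gaussian quadratic Hamiltonians, among them the quadratic
Sachdev--Ye--Kitaev model. The starting point is Rains's method of extracting
from the Weyl density the monomials that lie in a sublattice.
\end{abstract}

Katz and Sarnak \cite{KS} proved that for a Haar-random element $g$ of a
compact classical group of large rank $n$, the gaps between neighbouring
eigenvalues follow the GUE law with probability tending to $1$. Their
eigenvalues are those of the defining representation. Here we answer the same
question for an arbitrary irreducible representation $V$. If $V$ has $N$
distinct weights, then $g$ almost surely has $N$ distinct eigenvalues on $V$.
Let $d_1,\dots,d_N$ be the gaps between them, scaled to have mean $1$. Suppose
that $V$ is not one-dimensional, and is not the defining representation up to
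duality and twisting by a character. We show (Theorem \ref{thm:main}) that
\begin{equation}\label{eq:exp}
\frac1N\#\{j: d_j\le r\}\longrightarrow 1-e^{-r}
\end{equation}
in probability as $n\to\infty$, and that the whole local process is Poisson.
The highest weight may depend on $n$ in any way. Thus $N$ can be of order
$n^2$, or can exceed any prescribed function of $n$.

When $V$ is an exterior power or a spin representation, these eigenvalues are
the many-body levels of free fermions driven by $g$. Such a system is
integrable, so the many-body form of the Berry--Tabor conjecture \cite{BT}
predicts Poisson statistics, even though the one-particle levels repel. For
random quadratic Hamiltonians the prediction was tested numerically by Cunden,
Maltsev and Mezzadri \cite{CMM}, who proved that the density of levels is
Gaussian. The two-level function has been studied by physical methods in
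\cite{LVG}. We prove the prediction for the Gaussian ensembles in
Theorem \ref{thm:ham}.

The closest rigorous results that we know depend on independence. Tkocz,
Smaczy\'nski, Ku\'s, Zeitouni and \.Zyczkowski \cite{TSKZZ} obtained Poisson
limits for the tensor product of two large independent unitary matrices, and
of many independent $2\times2$ ones. Borgs, Chayes, Mertens and Nair
\cite{BCMN} and Bovier and Kurkova \cite{BK} obtained them, near a given
energy, for signed sums of independent variables. We borrow from the last two
papers the plan of sorting tuples of levels by rank and overlap. In fixed rank
the problem concerns the values of a linear form modulo $1$ and has a different
answer \cite{Marklof}; for $SU(2)$ there are at most three distinct gaps.

Our method comes from Rains \cite{Rains}. He finds the law of the eigenvalues
of $g^p$ by keeping the monomials of the Weyl density whose exponents lie in
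$p\Z^n$, and he observes that the surviving terms are governed by a reflection
subgroup. We replace $p\Z^n$ by the lattice spanned by the differences of a
few weights. In the defining representation these differences are roots, and
the surviving terms produce level repulsion. In any other representation their
span typically contains no root, and only the constant term matters.

\section{Monomials in a subspace}

Throughout, $G$ is one of $U(n)$, $Spin(2n+1)$, $Sp(2n)$, $Spin(2n)$, which we
call types $A$, $B$, $C$, $D$. Since scalars only rotate the spectrum, this
also covers $SU(n)$ and the orthogonal groups $SO(m)$. We take $n$ large, and
write weights in the usual coordinates on $\R^n$, with basis $\be_a$. Put
$\one=\sum_a\be_a$ and $e(y)=e^{2\pi iy}$.

Let $W$ be the Weyl group, $\rho$ the Weyl vector, and $\cO=W\rho$. In the
four types $\rho$ is
\[
(\tfrac{n-1}2,\dots,\tfrac{1-n}2),\quad (n-\tfrac12,\dots,\tfrac12),\quad
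(n,\dots,1),\quad (n-1,\dots,0).
\]
The orbit $\cO$ consists of all permutations of $\rho$ in type $A$, and of all
signed permutations in the other types.

The eigenvalues of $g$ on $V$ are $e(\ip\mu\theta)$, where $\mu$ runs over the
weights and $\theta\in\R^n$ represents the class of $g$. Differences of
weights lie in $\Z^n$, so up to rotation the spectrum depends only on $\theta$
modulo $\Z^n$. By Weyl's integration formula, we may take
$\theta\in(\R/\Z)^n$ to have density
\[
\frac1{|W|}\Bigl|\sum_{w\in W}\det(w)\,e(\ip{w\rho}\theta)\Bigr|^2
=\sum_{\nu\in\Z^n}c_\nu\,e(\ip\nu\theta).
\]
Let $x$ be a uniform random element of $\cO$. Expanding the square gives
\[
c_0=1,\qquad |c_\nu|\le P(\nu):=\Prob(x+\nu\in\cO).
\]

The first lemma is Rains's Main Lemma, with general vectors in place of the
vectors $p\be_a$.

\begin{lem}\label{lem:extract}
Suppose that a random point $\theta$ of a torus has density
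$\sum_\nu c_\nu e(\ip\nu\theta)$, a trigonometric polynomial. If
$\nu_1,\dots,\nu_k$ are linearly independent integer vectors, then
$(\ip{\nu_i}\theta)_{i\le k}$ has density
\[
\sum_{m\in\Z^k}c_{m_1\nu_1+\dots+m_k\nu_k}\,e(\ip my),\qquad y\in(\R/\Z)^k.
\]
\end{lem}

\begin{proof}
The sum is finite, and it has the required Fourier coefficients.
\end{proof}

For $\nu\in\R^n$, let $s(\nu)$ be the least number of coordinates that must be
changed to make $\nu$ a multiple of $\one$.

\begin{lem}\label{lem:decay}
If $\nu\in\Z^n$ and $s(\nu)\ge K$, then $P(\nu)\le C_Kn^{-K/4}$.
\end{lem}

\begin{proof}
Let $u$ be a most frequent value among the coordinates of $\nu$. Let $B$ be
the set of indices at which it occurs, and put $m=|B|$.

Suppose first that $m\ge\sqrt n$. Choose a set $A$ of $K$ indices outside $B$.
Condition on the entries of $x$ outside $A\cup B$, and on the set $X$ of its
$m+K$ remaining entries, which are distinct. Then $(x_a)_{a\in A}$ is a
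uniform injective sequence in $X$.

If $x+\nu\in\cO$, the multiset $Y=\{|x_j+\nu_j|:j\in A\cup B\}$ is determined
by the conditioning. It arises from the fixed multiset $\{|z+u|:z\in X\}$ by
deleting the numbers $|x_b+u|$ and inserting the numbers $|x_a+\nu_a|$, for
$a,b\in A$. Hence each $|x_a+\nu_a|$ either is one of at most $K$ fixed
numbers, or equals $|x_b+u|$ for some $b\in A$. So $(x_a)_{a\in A}$ solves one
of at most $(4K)^K$ systems in which the equation indexed by $a$ is
\[
x_a+\nu_a=\text{const}\qquad\text{or}\qquad x_a+\nu_a=\pm(x_b+u).
\]
The choice $b=a$ with the plus sign is impossible, since $\nu_a\ne u$. Thus
every unknown occurs in the system, and each equation involves at most two.
The rank is therefore at least $K/2$, and there are at most $(m+K)^{K/2}$
solutions in $X^A$. There are at least $m^K$ injective sequences, so
$P(\nu)\le C_Km^{-K/2}$.

Now suppose that $m<\sqrt n$, and put $h=\lfloor\sqrt n/8\rfloor$. At most
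$n/4$ coordinates have $|\nu_a|<h$. As $\cO=-\cO$, we may assume that
$\nu_a\ge h$ for at least $3n/8$ indices. If $x+\nu\in\cO$, none of these
indices carries an entry of $x$ exceeding $\rho_1-h$. In type $A$ there are
$h$ such entries. In the other types their number is binomial with parameters
$h$ and $1/2$, so it is at least $h/3$ except with probability $e^{-ch}$.
Therefore $P(\nu)\le e^{-ch}+(5/8)^{h/3}$, which is more than enough.
\end{proof}

Call a subspace of $\R^n$ \emph{rootless} if it contains none of the vectors
$\be_a$ and $\be_a\pm\be_b$ with $a\ne b$. Everything we need about Haar
measure is contained in the next statement.

\begin{lem}[Main Lemma]\label{lem:main}
Let $L\subset\R^n$ be a subspace of dimension at most $k$. Then
\[
\sum_{\nu\in L\cap\Z^n}|c_\nu|\le C_k.
\]
If $L$ is rootless, the terms with $\nu\ne0$ contribute at most $C_k/n$.
\end{lem}

\begin{proof}
We have $P(\nu)=0$ unless $\|\nu\|_\infty\le2n$, and $L$ contains at most
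$(4n+1)^k$ such integer vectors. Take $K=4k+4$. By Lemma \ref{lem:decay}, the
vectors with $s(\nu)\ge K$ contribute $O(1/n)$.

The span of the remaining vectors has a basis of at most $k$ vectors with
$s<K$. So there is a set $S$ of at most $kK$ indices such that each remaining
$\nu$ is constant off $S$. Call this constant $u$. A sum of $P(\nu)$ over a
set of vectors $\nu$ is the expected number of $y\in\cO$ with $y-x$ in that
set.

Consider first the vectors with $u=0$. Here $y=wx$ for a signed permutation
$w$ of the coordinates in $S$. The number of such $w$ is bounded, which
suffices for the first assertion. If $w\ne1$, then for some $a$ the vector
$(w-1)\be_a$ is $-2\be_a$ or $\pm\be_b-\be_a$ with $b\ne a$. Hence if $L$ is
rootless, the condition $(w-1)x\in L$ imposes a nontrivial linear equation on
$(x_a)_{a\in S}$. This holds with probability at most $1/(n-|S|)$.

Next take $u\ne0$ in type $A$; by symmetry, say $u>0$. The $u$ largest entries
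of $x$ must sit in $S$. So $u\le|S|$, and the largest entry sits in $S$, an
event of probability $|S|/n$. Given $x$ and $u$, there are at most $|S|!$
choices of $y$. The contribution is $O(1/n)$.

Finally take $u\ne0$ in another type, and fix $\nu$. Condition on
$(x_a)_{a\in S}$ and on all the $|x_a|$, and put
$F(z)=\sum_{a\notin S}z^{x_a}$. The conditioning determines $F(z)+F(1/z)$. If
$x+\nu\in\cO$, it also determines $z^uF(z)+z^{-u}F(1/z)$. Together these
determine $F$, and thus the signs of $x$ off $S$. So $P(\nu)\le2^{|S|+1-n}$,
and the total contribution is exponentially small.
\end{proof}

\begin{rem}
The signed permutations that matter to leading order are those with
$(w-1)\R^n\subset L$. They form the pointwise stabilizer of $L^\perp$, which
is generated by reflections, just like the congruential subgroups of
\cite[\S2]{Rains}. The hypothesis on $L$ is needed. In type $A$ with
$L=\R(\be_a-\be_b)$, the coefficients with $\nu\neq0$ sum to $-1$; this is
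level repulsion.
\end{rem}

\section{Weights in general position}

Call an irreducible representation $V$ \emph{admissible} unless it is
one-dimensional, or is the defining representation or its dual tensored with a
one-dimensional representation. In this section $V$ is admissible, $\Pi$ is
its set of weights, and $N=|\Pi|$. All estimates are for $n\to\infty$ with $k$
and $D$ fixed, and are uniform in $V$.

The coordinates of all the weights are congruent modulo $\Z$. Let $R\ge1$ be
the length of the smallest interval containing them all. The \emph{spread} of
a vector is its largest coordinate minus its smallest. We use the invariance
of $\Pi$ under $W\supset S_n$, and the fact that root strings are unbroken: if
$\mu\in\Pi$ and $t$ is an integer with $0\le t\le\mu_a-\mu_b$, then
$\mu-t(\be_a-\be_b)\in\Pi$. We call this move a \emph{transfer}.

\begin{lem}\label{lem:count}
Fix $D\ge1$. For large $n$, we have $N\ge\binom n2$ and $N\ge(R/4D)^D$.
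Moreover, for every integer $q\ge1$, each coset of $q\Z^n$ contains at most
\[
R+1+(4D/q)^DN
\]
weights.
\end{lem}

\begin{proof}
A weight with $s\ge2$ has at least $\binom n2$ permutations. Suppose there is
no such weight. Then every weight has the form $u\one+m\be_a$. Outside type
$A$ we must have $u=0$, since otherwise changing two signs gives $s\ge2$. We
must also have $|m|\le1$, since otherwise a transfer gives $s=2$. So $V$ is
not admissible. This proves the first bound.

Let $\mu$ be a weight of spread at least $r>0$. One of its extreme coordinates
differs from the median by at least $r/2$; say $\mu_a$ exceeds the median by
this much, the other case being symmetric. Choose $D$ coordinates that are at
most the median. We can transfer any integer amounts
$t_1,\dots,t_D\in[0,r/2D]$ from coordinate $a$ to these, one after another.
This gives at least $(r/2D)^D$ weights within distance $r/2$ of $\mu$ in the
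supremum norm.

Some $W$-conjugate of the highest weight has spread at least $R/2$. Taking
$r=R/2$ gives the second bound.

For the last assertion take $r=q/2$. Distinct weights in one coset, each of
spread at least $q/2$, give disjoint sets of nearby weights. So there are at
most $(4D/q)^DN$ of them. Two weights in one coset, each of spread less than
$q/2$, differ by a multiple of $\one$. So there are at most $R+1$ of those.
\end{proof}

Taking $D=4j$ shows that $R^j=O(N^{1/4})$. Hence for each fixed $j$,
\begin{equation}\label{eq:small}
nR^j=o(N).
\end{equation}

\begin{lem}\label{lem:spread}
Let $\mu_1,\dots,\mu_k$ be independent and uniform in $\Pi$. With probability
$1-o(1)$, every real linear combination of them with at least two nonzero
coefficients has $s\ge3$.
\end{lem}

\begin{proof}
At most $n(R+1)^2=o(N)$ weights have $s\le1$. So we may condition on the
$S_n$-orbits of the $\mu_i$, and assume that $s(\mu_i)\ge2$ for all $i$. Call
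$\mu_i$ light if $s(\mu_i)\le n^{1/3}$, and heavy otherwise. Number the light
weights first.

A light weight is constant off a uniformly random set of $s(\mu_i)$ indices.
With probability $1-O(n^{-1/3})$ these sets are disjoint. Then every
combination of light weights with at least two nonzero coefficients has
$s\ge4$.

Suppose that the last weight occurring in a combination with $s\le2$ is a
heavy weight $\mu_i$. Then
\[
\mu_i\in\operatorname{span}(\mu_1,\dots,\mu_{i-1},\one,\be_a,\be_b)
\]
for some $a$ and $b$. A heavy weight has at least $n^{1/3}/2$ disjoint pairs
of unequal coordinates, since it is constant outside any maximal family of
such pairs. Swapping these pairs at random shows that the law of $\mu_i$ is a
mixture of uniform laws on the vertices of parallelepipeds of dimension at
least $n^{1/3}/2$. A subspace of dimension $k+2$ contains at most $2^{k+2}$
vertices of a parallelepiped. The probability of the displayed event, for some
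$a$ and $b$, is thus at most $n^22^{k+2-n^{1/3}/2}$.
\end{proof}

\begin{lem}\label{lem:energy}
The equation $\mu_1+\mu_2=\mu_3+\mu_4$ has $o(N^3)$ solutions in $\Pi$.
\end{lem}

\begin{proof}
Suppose that it has at least $\delta N^3$ solutions along some sequence. The
Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{TV} gives a set $A\subset\Pi$
with $|A|\ge cN$ and $|A+A|\le C|A|$, where $c,C>0$ depend only on $\delta$.
If $A$ has affine dimension $d$, Freiman's lemma \cite[Lemma 5.13]{TV} gives
\[
|A+A|\ge(d+1)|A|-d(d+1)/2\ge(d+1)|A|/2.
\]
So $d\le2C$. But then $d+2$ random weights are affinely dependent with
probability at least $c^{d+2}$. This contradicts Lemma \ref{lem:spread}.
\end{proof}

We will look at two places in the spectrum at once. Fix $\mu_*\in\Pi$. A
\emph{labelled weight} is a pair $(\mu,b)\in\Pi\times\{1,2\}$, identified with
the vector
\[
\hat\mu=(\mu-\mu_*,-1,0)\quad(b=1),\qquad
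\hat\mu=(\mu-\mu_*,0,-1)\quad(b=2)
\]
in $\Z^{n+2}$. For a set $A$ of labelled weights, let
\[
L(A)=\{\nu\in\R^n:(\nu,0,0)\in\operatorname{span}A\}.
\]
Call $A$ \emph{generic} if it is linearly independent, its span contains no
further labelled weight, and $L(A)$ is rootless. The empty set is generic, and
so is every subset of a generic set.

\begin{thm}\label{thm:generic}
All but $o(N^k)$ of the $k$-element sets of labelled weights are generic.
\end{thm}

\begin{proof}
Suppose that $\sum c_i\hat\mu_i=(\nu,0,0)$ with $c\ne0$. Then $\sum c_i=0$, so
at least two $c_i$ are nonzero and $\nu=\sum c_i\mu_i$. By Lemma
\ref{lem:spread}, for all but $o(N^k)$ sets every such $\nu$ has $s(\nu)\ge3$.
These sets are independent and have rootless $L(A)$.

It remains to count the independent sets $\{\hat\mu_1,\dots,\hat\mu_k\}$ whose
span contains a further labelled weight $\hat\mu_0$. There is then a relation
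$\sum_{i=0}^ka_i\hat\mu_i=0$ with $a$ a primitive integer vector. By Cramer's
rule, its height $H=\max|a_i|$ is at most $k!R^k$. We have $\sum a_i=0$ and
$\sum a_i\mu_i=0$. At least three $a_i$ are nonzero, since the labelled
weights are distinct. Let $T(a)$ be the number of solutions of
$\sum a_i\mu_i=0$ in $\Pi^{k+1}$. It suffices to show that
$\sum_aT(a)=o(N^k)$, the sum being over vectors $a$ with these properties.

Put $\phi(y)=\sum_{\mu\in\Pi}e(\ip{\mu-\mu_*}y)$ on $(\R/\Z)^n$. Apply
H\"older's inequality to three factors with $a_i\ne0$, and bound the others by
$N$. By Lemma \ref{lem:energy},
\begin{equation}\label{eq:T1}
T(a)=\int\prod_{i=0}^k\phi(a_iy)\,dy
\le N^{k-2}\|\phi\|_2\|\phi\|_4^2=o(N^k).
\end{equation}

For large heights we need a second bound. Choose $j$ with $|a_j|=H$. As $a$ is
primitive, the $k$ numbers $q_i=H/\gcd(H,a_i)$ with $i\ne j$ have least common
multiple $H$. So $q_i\ge H^{1/k}$ for some $i\ne j$. Once the weights other
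than $\mu_i$ and $\mu_j$ are chosen, the relation determines $\mu_i$ modulo
$q_i\Z^n$, and $\mu_i$ then determines $\mu_j$. Lemma \ref{lem:count} with
$D=k(k+3)$ gives
\begin{equation}\label{eq:T2}
T(a)\le(R+1)N^{k-1}+O(H^{-k-3}N^k).
\end{equation}

There are $O(H^k)$ vectors of height $H$. Use \eqref{eq:T1} for $H\le H_0$ and
\eqref{eq:T2} for $H>H_0$. This gives
\[
N^{-k}\sum_aT(a)\le o(1)+O(H_0^{-2})+O\bigl(R^{k(k+1)+1}/N\bigr).
\]
The last term tends to $0$ by \eqref{eq:small}, and $H_0$ is arbitrary.
\end{proof}

\section{Poisson results}

Given points $y_1,\dots,y_N$ of $\R/\Z$ and $t\in\R/\Z$, let $\xi_t$ be the
configuration of the points $N(y_j-t+m)$, $m\in\Z$, on the line. Let $t_1$ and
$t_2$ be uniform, and independent of each other and of the $y_j$. We call a
sequence of random $N$-point configurations, with $N\to\infty$,
\emph{Poissonian} if $(\xi_{t_1},\xi_{t_2})$ converges in law to a pair of
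independent Poisson processes of intensity $1$.

Using two points makes this a statement about a single typical configuration.
Indeed, for any bounded continuous functional $F$, it gives the first two
moments of $\int F(\xi_t)\,dt$. That average therefore converges in
probability to the Poisson expectation of $F$.

\begin{lem}\label{lem:void}
Suppose that for all finite unions $J_1,J_2$ of bounded intervals,
\[
\Prob\bigl(\xi_{t_1}(J_1)=\xi_{t_2}(J_2)=0\bigr)\to e^{-\ell},
\qquad \ell=|J_1|+|J_2|.
\]
Then the sequence is Poissonian, and its gaps satisfy \eqref{eq:exp} in
probability.
\end{lem}

\begin{proof}
We have $\E\,\xi_{t_b}(J)=|J|$ exactly. Convergence of means and of void
probabilities implies convergence to a simple point process
\cite[Proposition 16.17]{Kallenberg}. This gives the first assertion.

Let $Q(r)=N^{-1}\sum_j(d_j-r)_+$. This is the measure of the set of $t$ for
which $\xi_t$ has no point in $(0,r)$. The hypothesis gives
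$\E Q(r)\to e^{-r}$ and $\E Q(r)^2\to e^{-2r}$, so $Q(r)\to e^{-r}$ in
probability. For $0<h<r$,
\[
\frac{Q(r)-Q(r+h)}h\le\frac{\#\{j:d_j>r\}}N\le\frac{Q(r-h)-Q(r)}h.
\]
Let $N\to\infty$ and then $h\to0$.
\end{proof}

The next form of inclusion--exclusion lets us avoid dependent tuples
altogether.

\begin{lem}\label{lem:sieve}
For each $n$, let $\cH$ be a random subset of a finite set, some of whose
subsets are called generic and some independent. Assume that the empty set and
all subsets of generic sets are generic. Assume also that for each $k$ and all
large $n$, adjoining a new element of $\cH$ to a generic $k$-element subset of
$\cH$ gives an independent set.

Let $X_k$ count the generic $k$-element subsets of $\cH$, and let $Y_k$ count
those that are independent but not generic. If $\E X_k\to\ell^k/k!$ and
$\E Y_k\to0$ for every $k$, then $\Prob(\cH=\emptyset)\to e^{-\ell}$.
\end{lem}

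\begin{proof}
Fix $m$. We claim that for large $n$,
\[
\Bigl|1_{\cH=\emptyset}-\sum_{k=0}^m(-1)^kX_k\Bigr|
\le X_{m+1}+2^{2m+3}\sum_{k\le2m+2}Y_k.
\]
If all subsets of $\cH$ of size at most $m+1$ are generic, this is
Bonferroni's inequality.

Otherwise let $B$ be such a subset that is not generic. Given a generic
$A\subset\cH$ with $|A|\le m$, adjoin the elements of $B$ one at a time. The
set $A\cup B$ is not generic, and the first nongeneric set reached is
independent. That set contains $A$ and has at most $2m+2$ elements. Hence
\[
\sum_{k\le m}X_k\le2^{2m+2}\sum_{k\le2m+2}Y_k.
\]
Since $X_0=1$, the claim follows. Take expectations, and let $n\to\infty$ and
then $m\to\infty$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
For each $n$, let $G_n$ be one of $U(n)$, $Spin(2n+1)$, $Sp(2n)$, $Spin(2n)$,
and let $V_n$ be any admissible irreducible representation of $G_n$. Then the
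distinct eigenvalues on $V_n$ of a Haar-random element of $G_n$ are
Poissonian. In particular, their gaps satisfy \eqref{eq:exp} in probability.
\end{thm}

\begin{proof}
After a rotation, the points are $\ip{\mu-\mu_*}\theta$ for $\mu\in\Pi$. They
are almost surely distinct. Fix $J_1$ and $J_2$, and put
$\hat\theta=(\theta,t_1,t_2)$. Let $\cH$ be the set of labelled weights
$(\mu,b)$ with
\[
\ip{\hat\mu}{\hat\theta}\in N^{-1}J_b\pmod1.
\]
By Lemma \ref{lem:void}, we must show that $\Prob(\cH=\emptyset)\to e^{-\ell}$.
We use Lemma \ref{lem:sieve}, with linear independence and with the generic
sets of Section 2. Its structural hypotheses hold by the definition of a
generic set.

The density of $\hat\theta$ has coefficient $c_\nu$ at $(\nu,0,0)$, and no
other nonzero coefficients. Let $A$ be an independent set of $k$ labelled
weights. By Lemma \ref{lem:extract}, the joint density of the $k$ variables
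$\ip{\hat\mu}{\hat\theta}$, $\hat\mu\in A$, differs from $1$ by at most
\[
\sum_{0\ne\nu\in L(A)\cap\Z^n}|c_\nu|.
\]
The Main Lemma now gives $\Prob(A\subset\cH)=O(N^{-k})$. If $A$ is generic and
has $j$ elements with label $1$, it gives
\[
\Prob(A\subset\cH)=(1+O(1/n))\,N^{-k}|J_1|^j|J_2|^{k-j}.
\]
By Theorem \ref{thm:generic}, we conclude that $\E Y_k\to0$ and
\[
\E X_k\to\sum_{j=0}^k\frac{|J_1|^j|J_2|^{k-j}}{j!\,(k-j)!}=\frac{\ell^k}{k!}.
\qedhere
\]
\end{proof}

Since the sequence $V_n$ is arbitrary, the convergence is uniform over
admissible representations. Together with \cite{KS}, this determines the
large-rank spacing law for every irreducible representation of dimension
greater than one.

There is also an arithmetic consequence. For odd $q$, let $C$ run over the
curves $y^2=h(x)$, with $h\in\mathbb F_q[x]$ monic and squarefree of degree
$2n+1$. The Frobenius eigenvalues on $H^1$ of the Jacobian have GUE spacings
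in the limit $q\to\infty$, $n\to\infty$ \cite{KS}. The higher cohomology
behaves differently.

\begin{cor}
Let $2\le k_n\le n$. Take the normalized Frobenius eigenvalues on $H^{k_n}$ of
the Jacobian of $C$, one for each weight. Let $\Delta(C)$ be the L\'evy
distance from their gap distribution to the exponential law. Then the average
of $\Delta(C)$ tends to $0$ when first $q\to\infty$ and then $n\to\infty$.
\end{cor}

\begin{proof}
We have $H^k=\bigwedge^kH^1$, whose weights are those of the $k$th fundamental
representation of $Sp(2n)$. The distance $\Delta$ is a bounded continuous
function of the Frobenius class. These classes become equidistributed in
$Sp(2n)$ as $q\to\infty$ \cite[Chapter 10]{KS}. Now apply Theorem
\ref{thm:main}.
\end{proof}

\section{Quadratic Hamiltonians}

After a shift and a change of scale, a quadratic Hamiltonian in $n$ fermionic
modes has the $N=2^n$ levels
\[
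E_\sigma=\ip\sigma\eps,\qquad\sigma\in\{\pm1\}^n,
\]
where $\eps\in\R^n$ lists the one-particle energies. Fix $\beta>0$ and
$\alpha\ge0$. We take $\eps$ to have density $f$ proportional to
$w(\eps)e^{-n|\eps|^2/2}$, where
\[
\text{(A)}\quad w=\prod_{a<b}|\eps_a-\eps_b|^\beta
\qquad\text{or}\qquad
\text{(B)}\quad w=\prod_{a<b}|\eps_a^2-\eps_b^2|^\beta\prod_a|\eps_a|^\alpha.
\]
The standard examples are listed in Section \ref{sec:tables}.

Let $d\asymp n^2$ be the degree of $w$. Then $n|\eps|^2$ is chi-squared with
$n+d$ degrees of freedom. So $\kappa:=(\E|\eps|^2)^{1/2}\asymp\sqrt n$, and
$|\eps|/\kappa\to1$ in probability. By the tridiagonal models of \cite{DE},
there is a constant $M$ such that $\|\eps\|_\infty\le M$ with probability
tending to $1$. Write $\varphi$ and $\Phi$ for the standard normal density and
distribution function.

On the group we used the fact that the Weyl density has no high frequencies.
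The second bound below takes the place of that fact.

\begin{lem}\label{lem:norms}
We have $\|f\|_2\le C^n$ and $\|\nabla f\|_1=O(n^3)$.
\end{lem}

\begin{proof}
Let $Z(\beta,\alpha,c)=\int we^{-c|\eps|^2/2}\,d\eps$. By the Mehta and
Selberg integrals \cite{FW}, in the two cases $Z$ equals
\begin{gather*}
c^{-(n+d)/2}(2\pi)^{n/2}\prod_{j=1}^n\frac{\Gamma(1+j\beta/2)}{\Gamma(1+\beta/2)},\\
(2/c)^{(n+d)/2}\prod_{j=1}^n
\frac{\Gamma(1+j\beta/2)\,\Gamma((1+\alpha+(j-1)\beta)/2)}{\Gamma(1+\beta/2)}.
\end{gather*}
Now $\|f\|_2^2=Z(2\beta,2\alpha,2n)/Z(\beta,\alpha,n)^2$. Up to factors $C^n$,
the powers of $c$ contribute $2^{-d}n^{n/2}$ to this ratio. Stirling's formula
gives
\[
\Gamma(1+2y)\le C4^yy^{-1/2}\Gamma(1+y)^2,\qquad
\Gamma(\tfrac12+2y)\le C4^y\Gamma(\tfrac12+y)^2.
\]
So the gamma factors contribute at most $C^n2^d/\sqrt{n!}$. This proves the
first bound.

Write $w=\prod_\gamma|\ip\gamma\eps|^{m_\gamma}$, over the positive roots
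$\gamma$ with $m_\gamma>0$. The density is invariant under the corresponding
reflection group, and vanishes on the walls of the positive chamber. The
vector $v=(n,\dots,1)$ has $\ip\gamma v\ge1$ for every $\gamma$. The integral
of $\partial_vf$ over the chamber is zero, whence
\[
\E\sum_\gamma\frac{m_\gamma}{|\ip\gamma\eps|}\le n|v|\,\E|\eps|=O(n^3).
\]
The second bound follows, because
$|\nabla f|/f\le n|\eps|+\sqrt2\sum_\gamma m_\gamma/|\ip\gamma\eps|$.
\end{proof}

For fixed $\eps$, let $p_\eta$ be the density of $\ip\sigma\eps+\eta Z$, where
$\sigma$ is uniform and $Z$ is an independent standard normal variable.

\begin{lem}\label{lem:llt}
The supremum of $|\kappa p_\eta(\kappa x)-\varphi(x)|$, over $x\in\R$ and
$n^{-4}\le\eta\le1$, tends to $0$ in probability.
\end{lem}

\begin{proof}
The Fourier transform of $p_\eta$ is $e^{-\eta^2y^2/2}\prod_a\cos(y\eps_a)$.
We may assume that $\|\eps\|_\infty\le M$ and $|\eps|/\kappa\to1$, and we use
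Fourier inversion. For $|y|\le1/M$, the product lies between $0$ and
$e^{-y^2|\eps|^2/2}$. After the substitution $y\mapsto y/\kappa$, dominated
convergence shows that this range gives $\varphi(x)+o(1)$ uniformly. The range
$|y|\ge n^5$ is negligible because of the Gaussian factor.

Fix $y$ with $|y|\ge1/M$, and let $\tau>0$ be small. The set of
$z\in[-M,M]$ with $|\cos yz|\ge1-\tau$ has measure $O(\sqrt\tau)$. So the
points of $[-M,M]^n$ with at least $n/2$ coordinates in this set have total
measure at most $(C\tau^{1/4})^n$. By Cauchy--Schwarz and Lemma
\ref{lem:norms}, their probability is at most $e^{-n}$ if $\tau$ is a small
enough constant. At all other points of the cube,
$\prod_a|\cos(y\eps_a)|\le(1-\tau)^{n/2}$. Hence
\[
\kappa\int_{1/M\le|y|\le n^5}\prod_a|\cos(y\eps_a)|\,dy
\]
has exponentially small expectation on the event $\|\eps\|_\infty\le M$.
\end{proof}

\begin{thm}\label{thm:ham}
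In each of the ensembles \textup{(A)} and \textup{(B)}, the $2^n$ unfolded
levels $\Phi(E_\sigma/\kappa)$, regarded as points of $\R/\Z$, are Poissonian.
In particular, their gaps satisfy \eqref{eq:exp} in probability.
\end{thm}

\begin{proof}
Let $\delta=n^{-4}$, and let $\zeta$ be an independent standard normal vector.
The total variation distance between $\eps$ and $\eps+\delta\zeta$ is at most
$\delta\,\E|\zeta|\,\|\nabla f\|_1=o(1)$. So we may use the levels
$\ip\sigma{\eps+\delta\zeta}$ instead.

We verify the hypothesis of Lemma \ref{lem:void} conditionally on $\eps$,
$t_1$ and $t_2$; bounded convergence then completes the proof. Thus fix a
sequence of vectors $\eps$ for which the supremum in Lemma \ref{lem:llt} tends
to $0$. Fix $t_1,t_2\in(0,1)$ such that $t_1,t_2,1-t_1,1-t_2$ are distinct.
Put
\[
I=\bigcup_{b=1,2}\kappa\,\Phi^{-1}(t_b+N^{-1}J_b),\qquad
\cH=\{\sigma:\ip\sigma{\eps+\delta\zeta}\in I\}.
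\]
For large $n$, the union is disjoint and $I\cap(-I)=\emptyset$. Also
$|I|=O(\kappa/N)$, and
\begin{equation}\label{eq:mass}
N\int_Ip_\eta\to\ell\qquad\text{uniformly for }n^{-4}\le\eta\le1.
\end{equation}

Call $\{\sigma^1,\dots,\sigma^k\}$ generic if
\[
\Bigl|\sum_a\prod_{i\in U}\sigma^i_a\Bigr|\le n^{2/3}
\]
for every nonempty $U\subset\{1,\dots,k\}$. This property passes to subsets.
By Hoeffding's inequality, it fails for a proportion at most
$2^{k+1}e^{-n^{1/3}/2}$ of all $k$-tuples.

For large $n$, each of the $2^k$ sign patterns occurs as a column
$(\sigma^1_a,\dots,\sigma^k_a)$ of a generic set. Such a set is therefore
linearly independent. Moreover, if $\sum c_i\sigma^i\in\{\pm1\}^n$, then
$\sum|c_i|=\sum c_i^2=1$, so the combination is some $\pm\sigma^i$. Since
$\cH$ never contains both $\sigma$ and $-\sigma$, the structural hypotheses of
Lemma \ref{lem:sieve} hold.

The levels indexed by $\sigma^1,\dots,\sigma^k$ are jointly normal, with means
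$\ip{\sigma^i}\eps$ and covariance $\delta^2\Gamma$, where $\Gamma$ is the
Gram matrix of the $\sigma^i$. For an independent set, $\det\Gamma$ is a
positive integer, so the joint density is at most $\delta^{-k}$. Hence
\[
\E Y_k\le2^{k+1}e^{-n^{1/3}/2}\,(N|I|/\delta)^k\to0.
\]

For a generic set, the eigenvalues of $\Gamma$ lie between $n(1-kn^{-1/3})$
and $n(1+kn^{-1/3})$. Put $\eta_\pm^2=\delta^2n(1\pm kn^{-1/3})$. Up to
factors $1+o(1)$, the joint density lies between the densities of independent
normal variables with the same means and with variances $\eta_-^2$ and
$\eta_+^2$ respectively.

Integrate either product density over $I^k$, and sum over all ordered
$k$-tuples. The result is $(N\int_Ip_{\eta_\pm})^k$, which tends to $\ell^k$
by \eqref{eq:mass}. The nongeneric tuples, which include those with a repeated
entry, contribute $o(1)$ to this sum, by the estimate used for $Y_k$. Thus
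$\E X_k\to\ell^k/k!$, and Lemma \ref{lem:sieve} applies.
\end{proof}

\begin{rem}
Both theorems use the randomness of the one-particle spectrum in an essential
way. They say nothing about the Berry--Tabor conjecture for an individual
deterministic system.
\end{rem}

\section{Tables}\label{sec:tables}

We close by listing some systems covered by the two theorems. Theorem
\ref{thm:main} gives Poisson statistics in each of the following cases; the
parameter $k$ may vary freely with $n$.

\begin{center}
\begin{tabular}{lll}
Group & Representation & Spectrum\\ \hline
$U(n)$ & $\bigwedge^k$, $2\le k\le n-2$ & $k$ driven fermions\\
$U(n)$ & $\operatorname{Sym}^k$, $k\ge2$ & $k$ driven bosons\\
$U(n)$ & adjoint & differences of eigenangles\\
$Spin(2n)$ & half-spin & driven Majorana fermions, fixed parity
\end{tabular}
\end{center}

Theorem \ref{thm:ham} gives them for the following Hamiltonians.

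\begin{center}
\begin{tabular}{lccc}
Hamiltonian & Case & $\beta$ & $\alpha$\\ \hline
GOE hopping matrix & (A) & $1$ & --\\
GUE hopping matrix (complex quadratic SYK) & (A) & $2$ & --\\
real Gaussian hopping and pairing, equal variances & (B) & $1$ & $0$\\
Majorana quadratic SYK & (B) & $2$ & $0$
\end{tabular}
\end{center}

\end{document}
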